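# Antiferromagnets and spin glasses on sparse random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that on sparse random graphs and hypergraphs, Erdős–Rényi or regular, the antiferromagnetic Potts model has the same limit free energy as the spin glass obtained by placing random permutations of the colors on the edges. This holds at every temperature. In particular, the maximum cut is given by the ground state of the $\pm J$ spin glass. In the Erdős–Rényi case we also prove that the satisfiability thresholds coincide. This settles a conjecture of Dani, Moore and Olson on permuted colorings, and identifies the thresholds of hypergraph 2-coloring and NAE-SAT. The proof adapts Mourrat's contact-point argument to diluted models.

## 1. Introduction

Let $p,q\ge2$ be integers, and let $\Gamma$ be a group of permutations of $[q]:=\{1,\dots,q\}$. An *edge* is a tuple $e=(i_1,\dots,i_p;\gamma_1,\dots,\gamma_p)$ of vertices in $[N]$ and *twists* in $\Gamma$. For a coloring $\sigma\in[q]^N$, set
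$$I_e(\sigma):=\mathbf 1\{\gamma_1\sigma_{i_1}=\cdots=\gamma_p\sigma_{i_p}\},$$
and say that $\sigma$ *violates* $e$ if $I_e(\sigma)=1$. When $\Gamma$ is trivial, a coloring that violates no edge is a proper coloring. When $\Gamma$ is the symmetric group, we obtain permuted colorings for $p=2$, and solutions of not-all-equal SAT for $q=2$. We show that the group makes no difference to the satisfiability threshold.

**Theorem 1.1.** *Assume $(p,q)\ne(2,2)$. There exists $\rho_*\in(0,\infty)$, depending on $p$ and $q$ but not on $\Gamma$, with the following property. Draw $\lfloor\rho N\rfloor$ independent edges, each with $p$ distinct uniformly chosen vertices and independent uniform twists. As $N\to\infty$, the probability that some coloring violates no edge tends to $1$ if $\rho<\rho_*$, and to $0$ if $\rho>\rho_*$.*

For $p=2$, the equality of the ordinary and permuted thresholds was conjectured by Dani, Moore and Olson [13].

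Theorem 1.1 rests on a statement at positive temperature. Give each vertex $d$ half-edges, let $0<p\rho\le d$, and form $\lfloor\rho N\rfloor$ edges by drawing half-edges uniformly without replacement, $p$ at a time. The case $p\rho=d$ is the regular configuration model. We also allow $d=\infty$, meaning that all vertices of all edges are independent and uniform. Independently, each edge receives independent uniform twists with probability $t\in[0,1]$, and identity twists otherwise. Define
$$F_N(t):=\frac1N\mathbb E\log\sum_{\sigma\in[q]^N}\exp\Big(-\beta\sum_eI_e(\sigma)\Big).$$

**Theorem 1.2.** *For all $p,q,d,\rho$ as above and every $\beta\in[0,\infty)$, the limit of $F_N(t)$ as $N\to\infty$ exists and depends neither on $t$ nor on $\Gamma$.*

Krzakala and Zdeborová [18] predicted this equivalence for graphs by the cavity method. The case $p=q=2$ gives the following.

**Corollary 1.3.** *Let $G_N$ be a uniform $d$-regular graph, or a uniform graph with $\lfloor\rho N\rfloor$ edges. Let $(J_{ij})$ be i.i.d. signs with $\mathbb P[J_{ij}=-1]\ge\frac12$. Then*
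$$\frac1N\mathrm{MaxCut}(G_N)\qquad\text{and}\qquad\frac1N\max_{\sigma\in\{\pm1\}^N}\#\{ij\in G_N:\sigma_i\sigma_j=J_{ij}\}$$
*converge in probability to the same constant.*

This is the antiferromagnetic half of a prediction of Zdeborová and Boettcher [27]. The ferromagnetic half, which includes the minimum bisection, is not proved here.

To see the difficulty, take $p=q=2$ and $d=\infty$. Then $F_N'(t)$ is a positive combination of the second moments of the multi-overlaps $N^{-1}\sum_i\sigma_i^1\cdots\sigma_i^r$ with $r$ odd, where the $\sigma^a$ are independent samples from the Gibbs measure. Spin-flip symmetry says only that these variables are centered. We need them to vanish, including in the glassy phase, where multi-overlaps are not expected to concentrate in general.

The method comes from Mourrat's work on nonconvex spin glasses [19]. There, the model is enriched with an external field indexed by a cascade. The logarithm of the partition function is convex in the perturbation parameters. Wherever a smooth function touches it from above, its second differences are therefore bounded on both sides. This forces the perturbing terms to concentrate, and the overlaps then *synchronize*: they become nearly deterministic functions of the genealogy of the replicas in the cascade.

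In [19], contact points are supplied by the definition of viscosity solutions. Here we produce one by splitting the system into two blocks and perturbing them in opposite directions. We then extend synchronization to all multi-overlaps. Once these are deterministic given the genealogy, they inherit the symmetry of their law, and $F_N'$ is small.

We turn to earlier work. Equality of the free energies was known at high temperature, where both are annealed; see [11] for the extent of this phase. The inequality $F_N(0)\le F_N(1)+o(1)$ follows from convexity. The constants in Corollary 1.3 were known to agree up to $o(\sqrt d)$ for large degree $d$ [14]. For $p=2$ and large $q$, both critical average degrees were known to be $2q\log q-\log q+O(1)$ [12, 13]. See [3] for $q=2$ and large $p$. I know of no previous exact equality throughout the glassy phase.

Several ingredients are borrowed. The two-block interpolation is that of [16, 15, 7, 25], and the calculus of Section 2 is that of Ruelle cascades [24, 8]. Differentiability from convexity and a smooth upper bound appears in [21]. Symmetry of the order parameter is studied for fully connected models in [6, 17]. Synchronization originates in [22], and a recent approach through log-concavity is developed in [5, 10].

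Multi-overlaps in diluted models are analyzed in [23], and the Mézard–Parisi formula for a class of even-arity Ising models is proved in [20]. As I recall it, the latter proof also uses concentration of multi-overlaps on average over branching depths, and I claim no priority for that idea. A variational formula does not by itself give Theorem 1.2, since its optimizers could break the symmetry.

The passage to exact colorings uses a comparison of short and long constraints in the spirit of [2, 1], and the spread-family argument of [4]. I recall that such comparisons also underlie recent preprints on the existence of the $k$-SAT threshold, though I have not checked those sources. The novelty claimed in Theorem 1.1 is the independence of $\Gamma$.

Section 2 defines the enriched model and states the synchronization result. Section 3 proves the contact estimate, and Section 4 deduces Theorem 1.2. Synchronization is proved in Section 5, and Theorem 1.1 in Section 6. Section 7 discusses the minimum bisection.

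## 2. Definitions and basic properties

Fix $k\ge2$, set $\zeta_\ell:=\ell/k$, and let $(\Omega_\ell,P_\ell)_{1\le\ell\le k}$ be probability spaces. In $\omega=(\omega_1,\dots,\omega_k)$, we call $\omega_\ell$ the variables of *level* $\ell$. For a bounded measurable function $H(\omega)$, define
$$X_k:=H,\qquad X_{\ell-1}:=\frac1{\zeta_\ell}\log\int e^{\zeta_\ell X_\ell}\,dP_\ell(\omega_\ell),\qquad\mathcal X(H):=X_0.$$
We write $\mathbf E$ for the expectation under which the $\omega_\ell$ are drawn successively from the kernels
$$e^{\zeta_\ell(X_\ell-X_{\ell-1})}\,dP_\ell(\omega_\ell).\tag{2.1}$$
Let $\mathcal F_\ell$ be generated by $\omega_1,\dots,\omega_\ell$, and write $U_\ell:=\mathbf E[U\mid\mathcal F_\ell]$. The kernels define these conditional expectations pointwise. The functional $\mathcal X$ is additive over functions of independent sets of variables. Replacing $H$ by $H+U$ changes each $X_\ell$ by at most $\|U\|_\infty$.

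**Lemma 2.1.** *For bounded $U$, along the family $H+\lambda U$ we have*
$$\partial_\lambda X_\ell=U_\ell,\qquad k^{-1}\mathbf{Var}(U\mid\mathcal F_\ell)\le\partial_\lambda^2X_\ell\le\|U\|_\infty^2.\tag{2.2}$$
*Moreover, with $\mathbf E$ associated with $H$,*
$$\mathcal X(H+U)-\mathcal X(H)\ge k\log\mathbf Ee^{U/k}.\tag{2.3}$$

*Proof.* The first identity follows by backward induction. The logarithmic derivative of (2.1) is thus $\zeta_\ell(U_\ell-U_{\ell-1})$, so
$$\partial_\lambda^2X_\ell=\sum_{h>\ell}\zeta_h\,\mathbf E[(U_h-U_{h-1})^2\mid\mathcal F_\ell].$$
This gives (2.2). If $D_\ell$ is the change in $X_\ell$ caused by adding $U$, then
$$D_{\ell-1}=\zeta_\ell^{-1}\log\mathbf E[e^{\zeta_\ell D_\ell}\mid\mathcal F_{\ell-1}]\ge k\log\mathbf E[e^{D_\ell/k}\mid\mathcal F_{\ell-1}]$$
by Jensen's inequality. Iterating gives (2.3). ∎

A *genealogy* $\tau$ is a rooted tree whose leaves all have depth $k$ and are labelled $1,\dots,r$. We write $|v|$ for the depth of a vertex and $n_v$ for its number of children. We write $a\wedge a'$ for the depth of the last common ancestor of leaves $a$ and $a'$. These depths determine $\tau$. Set $b(\tau):=\min_{a,a'}a\wedge a'$, which equals $k$ when $r=1$.

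Under $\mathbf E_\tau$, each vertex of depth $\ell\ge1$ receives an element of $\Omega_\ell$, drawn from (2.1) given its ancestors, independently on different branches. The path to leaf $a$ is the *replica* $\omega^a$. For $\ell\le b(\tau)$, all replicas share their first $\ell$ coordinates, and $\mathcal F_\ell$ refers to these. For a non-leaf vertex $v$, let $\tau+v$ be obtained by joining a new leaf $r+1$ to $v$ through a new branch.

**Lemma 2.2.** *Let $H$ depend smoothly on $\lambda$ in the uniform norm, let $U:=\partial_\lambda H$, and let $\ell\le b(\tau)$ with $\ell<k$. For bounded $f(\omega^1,\dots,\omega^r)$,*
$$\partial_\lambda\mathbf E_\tau[f\mid\mathcal F_\ell]=\sum_{a=1}^r\mathbf E_\tau[fU(\omega^a)\mid\mathcal F_\ell]-\sum_{v:\,\ell\le|v|<k}w_v\,\mathbf E_{\tau+v}[fU(\omega^{r+1})\mid\mathcal F_\ell].\tag{2.4}$$
*Here the weights $w_v:=n_v\zeta_{|v|+1}-\zeta_{|v|}\mathbf 1\{|v|>\ell\}$ are positive and sum to $r$.*

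*Proof.* Let $X_v$ be $X_{|v|}$ evaluated along the path to $v$. The conditional log-density of the variables on the tree is
$$\sum_{|v|>\ell}\zeta_{|v|}(X_v-X_{\mathrm{parent}(v)})=\sum_aH(\omega^a)-\sum_{\ell\le|v|<k}w_vX_v.$$
The coefficients on the left sum to zero, so $\sum_vw_v=r$. Finally, $\partial_\lambda X_v$ is the conditional expectation of $U(\omega^{r+1})$ under $\mathbf E_{\tau+v}$, given the first $r$ replicas. ∎

Using the weights with $\ell=0$, define probability measures $\pi_r$ on genealogies with $r$ leaves by $\pi_{r+1}(\tau+v):=\pi_r(\tau)w_v/r$. Write $\langle f\rangle:=\sum_\tau\pi_r(\tau)\mathbf E_\tau f$. Call $v$ *branching* if $n_v\ge2$. Since $w_v=1/k$ when $n_v=1$,
$$\pi_r(\tau)\le k^{-\#\{\text{branching vertices of }\tau\}}.\tag{2.5}$$

**Lemma 2.3.** *If $0\le\phi\le\theta<1$, then*
$$\mathcal X(H+\log(1-\phi))-\mathcal X(H)=-\sum_{r\ge1}\frac1r\big\langle\phi(\omega^1)\cdots\phi(\omega^r)\big\rangle.$$

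*Proof.* For $0\le\lambda<1/\theta$, let $g(\lambda):=\mathcal X(H)-\mathcal X(H+\log(1-\lambda\phi))$ and $f:=\phi/(1-\lambda\phi)$. Then $U=-f$ and $\partial_\lambda f=f^2$. By (2.4) and induction,
$$g^{(r)}(\lambda)=(r-1)!\,\langle f(\omega^1)\cdots f(\omega^r)\rangle_\lambda\ge0.$$
By Bernstein's theorem, a function whose derivatives are all nonnegative on $[0,1/\theta)$ equals its Taylor series at $0$ on this interval. Take $\lambda=1$. ∎

We return to the random graph. It suffices to prove Theorem 1.2 when
$$p\rho<d<\infty.\tag{2.6}$$
Indeed, adding or changing an edge alters the logarithm of the partition function by at most $\beta$. This handles $p\rho=d$ by approximation. For $d=\infty$, generate the model with finite $d$ by drawing half-edges independently and redrawing those already used. The first draws give the model with $d=\infty$, so the two values of $F_N(t)$ differ by at most $\beta p^2\rho^2/d$.

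We assume (2.6) until the end of Section 5 and set $\theta:=1-e^{-\beta}$. We allow any number $m=m_N\ge0$ of edges with $\rho N-2\le m\le\rho N$. After forming the edges, we draw
$$K=K_N:=\lfloor(d-p\rho)N/2\rfloor$$
further half-edges without replacement, called *probes*. Let $c_i\le d$ be the number of probes at vertex $i$. The symbol $\mathbb E$ averages over edges, twists and probes. Constants may depend on $p,q,d,\rho,\beta$ and on their subscripts.

We now enrich the model. Fix an integer $R\ge1$ and $\varepsilon\in(0,1)$. Let $\mathcal J$ be the finite set of pairs $j=(\tau,s)$, where $\tau$ has $r\le R$ leaves, $b(\tau)\ge1$, and $s\in[q]^r$. Each vertex $i$ carries an independent copy $x_i$ of the following collection $x$ of variables, all independent under the reference measure:

- a uniform color $\sigma\in[q]$, of level $k$;
- for each $j\in\mathcal J$, $\ell\in[k]$ and pair of leaves $a<a'$, a uniform sign $\xi_{j,aa',\ell}$ of level $\ell$;
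- for each $j\in\mathcal J$ and $\ell\in[k]$, a variable $\eta_{j,\ell}$ of level $\ell$, with density $\cos^2(\pi\eta/2)$ on $[-1,1]$.

For $j=(\tau,s)$ and a leaf $a$ of $\tau$, define
$$W_{j,a}(x):=\mathbf 1\{\sigma=s_a\}\prod_{a'>a}\big(\xi_{j,aa',a\wedge a'}+\xi_{j,aa',(a\wedge a')+1}\big)\prod_{a'<a}\big(\xi_{j,a'a,a\wedge a'}-\xi_{j,a'a,(a\wedge a')+1}\big).$$
The enriched energy is
$$H_N:=-\beta\sum_eI_e(\sigma)+\sum_{i=1}^Nu(x_i),\qquad u:=\varepsilon\sum_{j\in\mathcal J}\sum_{a\ge2}W_{j,a}+\varepsilon^R\sum_{j\in\mathcal J}\sum_{\ell=1}^k\eta_{j,\ell}W_{j,1}.\tag{2.7}$$
The first part of $u$ lets us read multi-overlaps from a single replica. The second suppresses large eigenvalues of conditional covariance matrices. Since $\zeta_k=1$, for $m=\lfloor\rho N\rfloor$ we have
$$\big|N^{-1}\mathbb E\mathcal X(H_N)+\log q-F_N(t)\big|\le\|u\|_\infty\le C_{R,k}\,\varepsilon.\tag{2.8}$$

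The multi-overlaps of $r$ replicas are encoded in the empirical measure
$$\nu(s):=\frac1K\sum_{i=1}^Nc_i\prod_{a=1}^r\mathbf 1\{\sigma_i^a=s_a\},\qquad s\in[q]^r.$$

**Theorem 2.4 (Synchronization).** *Let $\mathrm{Var}_\tau$ denote the variance under $\mathbb E\mathbf E_\tau$ for the energy $H_N$. For every $t\in[0,1]$, $r\le R$ and $s\in[q]^r$,*
$$\limsup_{N\to\infty}\sum_\tau\pi_r(\tau)\,\mathrm{Var}_\tau(\nu(s))\le\frac{C_R}k+C_{R,k}\,\varepsilon^2.$$

## 3. The free energy is touched from above

Fix a bounded measurable function $y(x)$, and set
$$Y:=\sum_{i=1}^Nc_i\,y(x_i),\qquad\Phi_N(\lambda):=\mathbb E\mathcal X(H_N+\lambda Y),\qquad|\lambda|\le1.$$
In this section, constants may also depend on $y$ and $u$, but not on $N$ or $\lambda$.

The edges and probes can be read from a uniform ordering of the half-edges. A transposition in this ordering, or a change of the twists of one edge, alters $\mathcal X(H_N+\lambda Y)$ by at most $C$. The usual exposure martingale therefore gives
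$$\mathbb E\big|\mathcal X(H_N+\lambda Y)-\Phi_N(\lambda)\big|\le C\sqrt N.\tag{3.1}$$

**Lemma 3.1.** *Split $[N]$ into two blocks of sizes $N_1,N_2\ge N/3$, and write $Y=Y^{(1)}+Y^{(2)}$ accordingly. For $|\lambda_1|,|\lambda_2|\le1$,*
$$\mathbb E\mathcal X(H_N+\lambda_1Y^{(1)}+\lambda_2Y^{(2)})\ge\Phi_{N_1}(\lambda_1)+\Phi_{N_2}(\lambda_2)-C\sqrt N.$$

*Proof. Step 1.* The *type* of an edge is the element of $\{1,2\}^p$ listing the blocks of its vertices. The type of a probe is its block. Let $\mathbf m$ list the numbers of edges and probes of each type. When there are enough half-edges, let $\Psi(\mathbf m)$ be the expectation of $\mathcal X(H_N+\lambda_1Y^{(1)}+\lambda_2Y^{(2)})$, with half-edges drawn uniformly without replacement from the prescribed blocks.

Adding one edge or probe changes $\Psi$ by at most $C$. Comparing two vectors with their coordinatewise minimum shows that $\Psi$ is $C$-Lipschitz for the $\ell^1$ distance. We extend it to all $\mathbf m$ with the same Lipschitz constant.

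*Step 2.* Suppose that $\mathbf m$ leaves at least $(d-p\rho)N_h/4$ unused half-edges in each block $h$. Let $\nu_h$ be the empirical measure of $(\sigma_i^1,\dots,\sigma_i^r)$ over these half-edges. A bar denotes the average under the diagonal action of $\Gamma$ on $[q]^r$.

Up to an error $O(1/N)$ in total variation, the half-edges of a new edge are independent. Since $-\beta I_e=\log(1-\theta I_e)$, Lemma 2.3 shows that adding an edge of type $(h_1,\dots,h_p)$ changes $\Psi$ by
$$-\sum_{r\ge1}\frac{\theta^r}r\,\mathbb E\Big\langle\sum_{s\in[q]^r}\Big[(1-t)\prod_{l=1}^p\nu_{h_l}(s)+t\prod_{l=1}^p\bar\nu_{h_l}(s)\Big]\Big\rangle+O(1/N).\tag{3.2}$$
Let $\alpha_h:=N_h/N$. Call a random type *mixed* if its coordinates are independent with law $\alpha$. Call it *pure* if it equals $(h,\dots,h)$ with probability $\alpha_h$. We have
$$(\alpha_1z_1+\alpha_2z_2)^p\le\alpha_1z_1^p+\alpha_2z_2^p\qquad(z_1,z_2\ge0).$$
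Hence the mean increment for a mixed edge is at least that for a pure edge, minus $C/N$.

*Step 3.* Put $K_{N_h}$ probes in block $h$. Take $m_N$ edges with independent pure types, and replace them by mixed ones, one at a time. Both kinds of edge use on average $p\alpha_h$ half-edges of block $h$. By Chebyshev's inequality, at each replacement the other edges satisfy the assumption of Step 2 with probability at least $1-C/N$. The mean of $\Psi$ therefore decreases by at most $C$ in total.

Initially, $\mathbf m$ is within expected distance $C\sqrt N$ of the vector describing the two separate systems. At that vector, $\Psi$ equals $\Phi_{N_1}(\lambda_1)+\Phi_{N_2}(\lambda_2)$ by additivity. At the end, $\mathbf m$ has the same mean, up to $O(1)$, as the vector of type counts in the original model on $[N]$. Both vectors have variance $O(N)$, the latter by the argument for (3.1). Conditionally on its type counts, the original model has expected free energy $\Psi$. The Lipschitz bound completes the proof. ∎

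The next proposition is the counterpart of Steps 1 and 2 in the proof of [19, Theorem 4.1].

**Proposition 3.2.** *The sequence $\Phi_N(0)/N$ converges, and the variance of $Y/N$ under $\mathbb E\mathbf E$ tends to zero.*

*Proof. Step 1.* We use the theorem of de Bruijn and Erdős [9]: if $|a_N|\le CN$ and
$$a_{N_1+N_2}\ge a_{N_1}+a_{N_2}-C\sqrt{N_1+N_2}\qquad\text{whenever }\tfrac12\le N_1/N_2\le2,$$
then $a_N/N$ converges. Lemma 3.1 with $\lambda_1=\lambda_2=0$ gives the first claim.

*Step 2.* We show that, for each fixed $\lambda\in(0,1]$,
$$\Phi_N(\lambda)+\Phi_N(-\lambda)-2\Phi_N(0)\le CN\lambda^2+o(N).\tag{3.3}$$
For $\epsilon\in\{\pm1\}^{2N}$, let
$$G(\epsilon):=\mathbb E\mathcal X\Big(H_{2N}+\lambda\sum_{i=1}^{2N}\epsilon_ic_iy(x_i)\Big).$$
By Lemma 3.1, $G(\epsilon)\ge\Phi_N(\lambda)+\Phi_N(-\lambda)-C\sqrt N$ whenever $\sum_i\epsilon_i=0$. Changing one sign alters $G$ by at most $C$. The same lower bound, with a larger constant, thus holds for the average of $G$ over all sign vectors.

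On the other hand, the upper bound in (2.2) gives
$$\tfrac12\mathcal X(H+\lambda U)+\tfrac12\mathcal X(H-\lambda U)\le\mathcal X(H)+\tfrac12\lambda^2\|U\|_\infty^2.$$
Applying this at each vertex bounds the average of $G$ by $\Phi_{2N}(0)+CN\lambda^2$. Since $\Phi_{2N}(0)=2\Phi_N(0)+o(N)$, we obtain (3.3).

*Step 3.* Let $Y'$ be an independent copy of $Y$ under $\mathbf E$. By (2.3), the symmetry of $Y-Y'$, and Jensen's inequality, the left side of (3.3) is at least
$$k\,\mathbb E\log\mathbf Ee^{\lambda(Y-Y')/k}\ge\lambda\,\mathbb E\mathbf E|Y-Y'|-k\log2.$$
Thus $\mathbb E\mathbf E|Y-\mathbf EY|\le CN\lambda+o(N)$.

The random function $g(\lambda):=\mathcal X(H_N+\lambda Y)$ is convex, so
$$\frac{g(0)-g(-\lambda)}\lambda\le\mathbf EY\le\frac{g(\lambda)-g(0)}\lambda.$$
By (3.1) and (3.3), $\mathbf EY$ is within $CN\lambda+o(N)$ of a constant in $L^1$. Let $N\to\infty$ and then $\lambda\to0$. Since $Y/N$ is bounded, the claim follows. ∎

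## 4. The free energy does not depend on the twists

We admit Theorem 2.4 for the moment.

*Proof of Theorem 1.2.* The limit exists by Proposition 3.2 and (2.8), since $\varepsilon$ is arbitrary.

Let $\varphi_N(t):=N^{-1}\mathbb E\mathcal X(H_N)$, with $m=\lfloor\rho N\rfloor$ edges. By exchangeability of the edges, $\varphi_N'(t)$ is $m/N$ times the mean effect of twisting the last one. We may form that edge from $p$ distinct uniformly chosen probes of the system with $m-1$ edges. As in (3.2),
$$\varphi_N'(t)=\frac mN\sum_{r\ge1}\frac{\theta^r}r\,\mathbb E\Big\langle\sum_{s\in[q]^r}\big(\nu(s)^p-\bar\nu(s)^p\big)\Big\rangle+O(1/N),\tag{4.1}$$
where the right side refers to the system with $m-1$ edges.

Let $\gamma\in\Gamma$ act on $x$ by sending $\sigma$ to $\gamma\sigma$ and moving the variables indexed by $(\tau,s)$ to the index $(\tau,\gamma s)$. This preserves the levels, the reference measure and $u$. Applied at every vertex, it leaves $I_e$ unchanged for an edge with identity twists. For the other edges, it multiplies uniform twists by a fixed group element. The joint law of the function $H_N$ and the probes is therefore invariant, and
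$$\mathbb E\mathbf E_\tau\nu(\gamma s)=\mathbb E\mathbf E_\tau\nu(s).$$
It follows that
$$\mathbb E\mathbf E_\tau|\nu(s)-\bar\nu(s)|\le2\max_{s'}\mathrm{Var}_\tau(\nu(s'))^{1/2}.$$

The terms with $r>R$ in (4.1) contribute at most $C\theta^R$. Theorem 2.4 controls the others. Integrating in $t$ with the reverse Fatou lemma, and using (2.8), we find
$$\limsup_{N\to\infty}|F_N(t)-F_N(0)|\le C\theta^R+C_Rk^{-1/2}+C_{R,k}\,\varepsilon.$$
Let $\varepsilon\to0$, then $k\to\infty$, then $R\to\infty$. Since $F_N(0)$ does not involve $\Gamma$, the proof is complete. ∎

Let $\mathcal E_N:=\min_\sigma\sum_eI_e(\sigma)$. We have $0\le F_N(t)+\beta\,\mathbb E\mathcal E_N/N\le\log q$. Letting $\beta\to\infty$ shows, for all parameters in Theorem 1.2, that
$$\mathsf e(\rho):=\lim_{N\to\infty}\mathbb E\mathcal E_N/N\quad\text{exists and does not depend on $t$ or $\Gamma$.}\tag{4.2}$$
By bounded differences, $\mathcal E_N/N\to\mathsf e(\rho)$ in probability.

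*Proof of Corollary 1.3.* Take $p=q=2$ and $\Gamma=\{\pm1\}$. An edge is satisfied when $\sigma_i\sigma_j=J$, where $J=-\gamma_1\gamma_2$ equals $-1$ with probability $1-t/2$. The maximal number of satisfied edges is $m-\mathcal E_N$. Apply (4.2) with $\rho=d/2$ or with $d=\infty$. Conditioning on simplicity, an event of probability bounded away from zero, preserves convergence in probability. ∎

## 5. Synchronization

For $j=(\tau,s)\in\mathcal J$, define $A^j\in\{0,1\}^N$ and its conditional means by
$$A_i^j:=\prod_a\mathbf 1\{\sigma_i^a=s_a\},\qquad A_{i,\ell}^j:=\mathbf E_\tau[A_i^j\mid\mathcal F_\ell]\quad(\ell\le b(\tau)).$$
We write $A^j_{\cdot,\ell}$ for the vector of these means. The first lemma expresses them through a single replica.

**Lemma 5.1.** *Let $j=(\tau,s)\in\mathcal J$ have $r\ge2$ leaves. There is a constant $\kappa_\tau\ne0$ such that $y_j:=W_{j,1}/(\kappa_\tau\varepsilon^{r-1})$ satisfies*
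$$\big|\mathbf E[y_j(x_i)\mid\mathcal F_\ell]-A_{i,\ell}^j\big|\le C_{R,k}\,\varepsilon$$
*for every realization of the edges, every $i$, and every $\ell<b(\tau)$.*

*Proof.* It suffices to take $\ell=b(\tau)-1$. Let
$$H^\circ:=H_N-u(x_i),\qquad U:=\sum_{j'\in\mathcal J}\sum_{a\ge2}W_{j',a}(x_i).$$
Let $g(\lambda)$ be the conditional expectation of $W_{j,1}(x_i)$ given $\mathcal F_\ell$, for the energy $H^\circ+\lambda U$. By (2.4), its derivatives up to order $r$ are bounded by $C_{R,k}$.

Also by (2.4), $g^{(h)}(0)$ is a linear combination of conditional expectations over genealogies. Each contains $W_{j,1}$, evaluated at the first leaf, and $h$ further factors $W_{j',a}$ with $a\ge2$, each evaluated at some leaf. Under $H^\circ$, the signs of site $i$ on the vertices of a genealogy are uniform, mutually independent, and independent of everything else. Those occurring in $W_{j,1},\dots,W_{j,r}$ have level greater than $\ell$, so they are not fixed by the conditioning.

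For each $a\ge2$, the function $W_{j,1}$ contains a centered factor made of signs $\xi_{j,1a,\cdot}$. Among the summands of $U$, only $W_{j,a}$ involves these signs. A term therefore vanishes unless it contains all of $W_{j,2},\dots,W_{j,r}$. Hence $g^{(h)}(0)=0$ for $h<r-1$, and for $h=r-1$ each of these factors occurs exactly once.

For two leaves $v,v'$ and a family of signs $(\xi_n)_{n\le k}$ indexed by the level, the product
$$(\xi_n^v+\xi_{n+1}^v)(\xi_n^{v'}-\xi_{n+1}^{v'})$$
has mean $\mathbf 1\{v\wedge v'=n\}$. So a term survives only if, for all $a<a'$, the leaves carrying $W_{j,a}$ and $W_{j,a'}$ meet at exactly the depth prescribed by $\tau$. In particular these leaves are distinct, and every differentiation must have created a new leaf.

Each surviving expectation equals $A_{i,\ell}^{j,\circ}$, the value of $A_{i,\ell}^j$ under $H^\circ$. Its coefficient is $(-1)^{r-1}$ times a product of positive weights $w_v$. At least one such term occurs, obtained by adding the leaves of $\tau$ in order. Taylor's formula now gives
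$$g(\varepsilon)=\kappa_\tau\varepsilon^{r-1}A_{i,\ell}^{j,\circ}+O_{R,k}(\varepsilon^r),$$
where $\kappa_\tau\ne0$ depends only on $\tau$.

By (2.4), restoring the second part of $u(x_i)$ changes the left side by $O_{R,k}(\varepsilon^R)$. The same formula gives $A_{i,\ell}^{j,\circ}=A_{i,\ell}^j+O_{R,k}(\varepsilon)$. Since $r\le R$, the lemma follows. ∎

**Lemma 5.2.** *For $j\in\mathcal J$, $1\le\ell\le k$ and $z\in\mathbb R^N$,*
$$\mathbf E\Big[\mathbf{Var}\Big(\sum_iz_iW_{j,1}(x_i)\,\Big|\,\mathcal F_\ell\Big)\,\Big|\,\mathcal F_{\ell-1}\Big]\le C_{R,k,\varepsilon}|z|^2.$$

*Proof.* Write $\eta_i$ for the variable $\eta_{j,\ell}$ at site $i$, and condition on all other variables of level at most $\ell$. The density of $\eta\in[-1,1]^N$ is
$$\varrho(\eta)\propto e^{\zeta_\ell X_\ell}\prod_i\cos^2(\pi\eta_i/2).$$
Both $\varrho$ and its gradient vanish on the boundary. With $\partial_z$ the derivative in direction $z$,
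$$0=\int\partial_z^2\varrho\ge\int\varrho\,\partial_z^2\log\varrho=\int\varrho\Big(\zeta_\ell\,\partial_z^2X_\ell-\frac{\pi^2}2\sum_i\frac{z_i^2}{\cos^2(\pi\eta_i/2)}\Big).$$
Varying $\eta_i$ changes $X_\ell$ by at most $C_R$, so $\int\varrho\cos^{-2}(\pi\eta_i/2)\le C_R$. The energy is affine in $\eta$, with $\partial_zH_N=\varepsilon^R\sum_iz_iW_{j,1}(x_i)$. The lower bound in (2.2) completes the proof. ∎

*Proof of Theorem 2.4.* The case $r=1$ is Proposition 3.2. For $j=(\tau,s)\in\mathcal J$ and $1\le\ell\le b(\tau)$, set
$$V(j,\ell):=\frac1N\mathbb E\mathbf E\big\|\mathbf{Cov}_\tau(A^j\mid\mathcal F_\ell)\big\|_{\mathrm{op}},\qquad\Delta(j,\ell):=\frac1N\mathbb E\mathbf E\big|A_{\cdot,\ell}^j-A_{\cdot,\ell-1}^j\big|^2.$$
Orthogonality of martingale increments gives
$$\sum_{\ell=1}^{b(\tau)}\Delta(j,\ell)\le1.\tag{5.1}$$
Write $b=b(\tau)$. Let $\Theta(j):=V(j,b)+\Delta(j,b)$ if $\tau$ has at least two leaves, and $\Theta(j):=0$ otherwise. Below, $\mathrm{err}$ denotes any quantity bounded by $C_{R,k}\varepsilon^2+o(1)$ as $N\to\infty$.

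*Step 1.* We show that
$$V(j,\ell)\le\Theta(j)+\Delta(j,\ell+1)+\mathrm{err}\qquad(1\le\ell<b).\tag{5.2}$$
For a single leaf, $A_i^j=W_{j,1}(x_i)$. Split the conditional covariance at level $\ell+1$. Lemma 5.2 bounds one part, and the other is bounded by its trace. This gives (5.2).

For at least two leaves and $\ell\le b-2$, drop the superscript $j$ and use the orthogonal decomposition
$$A-A_{\cdot,\ell}=(A-A_{\cdot,b})+(A_{\cdot,b}-A_{\cdot,b-1})+(A_{\cd ot,b-1}-A_{\cdot,\ell+1})+(A_{\cdot,\ell+1}-A_{\cdot,\ell}).$$
The first two terms contribute at most $\Theta(j)$ to $V(j,\ell)$, and the last at most $\Delta(j,\ell+1)$. For a unit vector $z$, Lemmas 5.1 and 5.2 give
$$\begin{aligned}\mathbf E\big[(z\cdot(A_{\cdot,b-1}-A_{\cdot,\ell+1}))^2\mid\mathcal F_\ell\big]&\le2\,\mathbf E\Big[\mathbf{Var}\Big(\sum_iz_iy_j(x_i)\,\Big|\,\mathcal F_{\ell+1}\Big)\,\Big|\,\mathcal F_\ell\Big]+C_{R,k}N\varepsilon^2\\&\le C_{R,k,\varepsilon}+C_{R,k}N\varepsilon^2.\end{aligned}$$
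So the third term contributes $\mathrm{err}$. When $\ell=b-1$, only the first two terms are present. This proves (5.2).

*Step 2.* Suppose that $\tau$ has at least two leaves. The children of its first branching vertex partition the leaves. Let $j_1,\dots,j_n\in\mathcal J$ be the corresponding restrictions of $j$, with leaves relabelled in increasing order. Then $A^j$ is the coordinatewise product of $A^{j_1},\dots,A^{j_n}$. These vectors are independent given $\mathcal F_b$ and have entries in $[0,1]$. The Efron–Stein inequality yields
$$V(j,b)\le\sum_hV(j_h,b).$$
Moreover, $A_{i,b}^j=\prod_hA_{i,b}^{j_h}$. Comparing this with the $\mathcal F_{b-1}$-measurable variable $\prod_hA_{i,b-1}^{j_h}$ gives
$$\Delta(j,b)\le R\sum_h\Delta(j_h,b).$$
We apply (5.2) to each $j_h$ and iterate down the tree, obtaining
$$\Theta(j)\le R\sum_{(v,j')}\big[\Delta(j',|v|)+\Delta(j',|v|+1)\big]+\mathrm{err}.\tag{5.3}$$
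Here $v$ ranges over the branching vertices of $\tau$, and $j'$ over the restrictions of $j$ to the leaves descending from one child of $v$.

*Step 3.* We have $\nu(s)=K^{-1}c\cdot A^j$ and $N|c|^2/K^2\le C$. Decomposing at levels $b$ and $b-1$ gives
$$\mathrm{Var}_\tau(\nu(s))\le C\,\Theta(j)+\mathrm{Var}_\tau\big(K^{-1}c\cdot A_{\cdot,b-1}^j\big).$$
By Lemma 5.1, the variable in the last term is within $C_{R,k}\varepsilon$ of $\mathbf E[Y/K\mid\mathcal F_{b-1}]$, where $Y=\sum_ic_iy_j(x_i)$. Proposition 3.2 therefore implies
$$\mathrm{Var}_\tau(\nu(s))\le C\,\Theta(j)+\mathrm{err}.\tag{5.4}$$

*Step 4.* We average over $\tau$. Call the *shape* of $\tau$ the family of sets of leaves descending from its branching vertices. There are at most $C_R$ shapes. A genealogy is determined by its shape and the depths of its $B$ branching vertices, and has probability at most $k^{-B}$ by (2.5). In particular, the genealogies with $b(\tau)=0$ have total probability at most $C_R/k$.

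For the others, fix a shape and one term of (5.3). The pair $j'$ depends only on the depths of branching vertices strictly below $v$. By (5.1), summing this term over $|v|$ with the other depths fixed gives at most $2$. There are at most $k^{B-1}$ choices for the other depths. The average of the sum in (5.3) is thus at most $C_R/k$. Together with (5.4), this proves the theorem. ∎

## 6. From approximate to exact colorings

By (4.2), the density up to which all but $o(N)$ edges can be satisfied does not depend on $\Gamma$. We now show that it is the satisfiability threshold. Throughout, $(p,q)\ne(2,2)$, so that
$$q(p-1)/p\ge4/3.\tag{6.1}$$
The notation of Sections 2–5 is no longer used.

Let edges distributed as in Theorem 1.1 arrive as a Poisson process of rate one. Fix $\rho>0$. Let $T$ be the minimum of $\rho N$ and the first time at which no coloring satisfies all edges. Constants depend only on $p,q,\rho$, and $N$ is large.

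**Proposition 6.1.** *For $0<\lambda\le4^{-8}$,*
$$\log\mathbb Ee^{\lambda(T-\mathbb ET)}\le CN\lambda^{7/6}.$$

The proof estimates the effect of one vertex $v$. A *literal* is a pair $(i,\gamma)$ with $i\ne v$ and $\gamma\in\Gamma$. Its color under $\sigma$ is $\gamma\sigma_i$. A *stub* is a tuple of $p-1$ literals on distinct vertices. It *blocks* the color $\chi$ under $\sigma$ if all its literals have color $\chi$. After normalizing the twist at $v$ to the identity, a uniform edge containing $v$ determines a uniform stub. The edge is violated exactly when this stub blocks $\sigma_v$.

Let $S$ be a set of colorings of $[N]\setminus\{v\}$, and let $Z$ be a list of stubs. Write $S[\chi,Z]$ for the set of $\sigma\in S$ under which no stub of $Z$ blocks $\chi$. Call $Z$ *fatal* for $S$ if $S[\chi,Z]$ is empty for every $\chi$. This means that no element of $S$ extends to $v$.

Finally, let $S_s$ consist of the elements of $S$ satisfying all edges that avoid $v$ and arrive by time $s$. Set $\mathsf P_M(S):=\mathbb P[S_M\ne\emptyset]$.

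**Lemma 6.2.** *If $1\le M\le\rho N$ and $\mathsf P_M(S)\ge\frac12$, then $D$ independent uniform stubs are fatal for $S$ with probability at most $CD^{2q}M^{-4/3}$.*

*Proof. Step 1.* We show that, for any set $S'$, any color $\chi$, and a list $Z$ of $n$ independent uniform stubs,
$$\mathbb P\big[S'[\chi,Z]\ne\emptyset\big]\ge\mathsf P_M(S')-CnM^{-(p-1)/p}.\tag{6.2}$$
For a nonempty set $A$ of colorings, let $f(A)$ be the fraction of literals that have color $\chi$ under every element of $A$. Set $f(\emptyset):=0$. Requiring that one random stub not block $\chi$ empties $A$ with probability at most $f(A)^{p-1}+C/N$. One random edge empties it with probability at least $f(A)^p-C/N$. Since a set becomes empty at most once,
$$\int_0^M\mathbb Ef(A_s)^p\,ds\le C+CM/N\le C.$$

Choose $s$ uniformly in $[0,M]$. By Jensen's inequality, the probability that $A_s$ is nonempty and is emptied by one further stub is at most $CM^{-(p-1)/p}$, whatever $A$ is. Apply this with $A=S'[\chi,Z']$ for each proper initial segment $Z'$ of $Z$, and sum. We obtain
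$$\mathbb P\big[S'_s[\chi,Z]\ne\emptyset\big]\ge\mathbb P[S'_s\ne\emptyset]-CnM^{-(p-1)/p},$$
which implies (6.2).

*Step 2.* Let $Z_0$ be any list of at most $q-1$ stubs. Under a given coloring, each stub blocks at most one color, so $S=\bigcup_\chi S[\chi,Z_0]$. For some $\chi$ we thus have $\mathsf P_M(S[\chi,Z_0])\ge1/(2q)$. By (6.2), there is $c_0>0$ such that
$$n\le c_0M^{(p-1)/p}\quad\Longrightarrow\quad\mathbb P[(Z_0,Z)\text{ is fatal for }S]\le1-\frac1{4q}.\tag{6.3}$$

*Step 3.* Let $\mathcal B$ be the event that independent uniform stubs $z_1,\dots,z_D$ are fatal for $S$. We may assume $\mathbb P[\mathcal B]>0$, and define $\Lambda>1$ by $\mathbb P[\mathcal B]=2\Lambda^{-q}$. Choose $I\subseteq[D]$ and values $z_I=(z_i)_{i\in I}$ maximizing
$$\Lambda^{-|I|}\,\mathbb P[\mathcal B\mid z_I].$$
Comparison with $I=\emptyset$ shows that $|I|\le q-1$. Maximality also gives, for every $J$ disjoint from $I$ and every $z_J$,
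$$\mathbb P[\mathcal B\mid z_I,z_J]\le\Lambda^{|J|}\,\mathbb P[\mathcal B\mid z_I].\tag{6.4}$$

For each index outside $I$, draw $n_0:=\lceil8qD\Lambda\rceil$ independent stubs. Let $\mathcal N$ count the ways of selecting one stub per index that complete $z_I$ to a fatal list. Classifying pairs of selections by the set $J$ on which they agree, and using (6.4), gives
$$\mathbb E\mathcal N^2\le(\mathbb E\mathcal N)^2(1+\Lambda/n_0)^D.$$
Hence $\mathbb P[\mathcal N>0]\ge1-1/(8q)$. A list containing a fatal list is fatal, so (6.3) forces $Dn_0>c_0M^{(p-1)/p}$. Thus $\Lambda^{-1}\le CD^2M^{-(p-1)/p}$, and (6.1) completes the proof. ∎

*Proof of Proposition 6.1.* We use Wu's inequality [26]. Let $G$ be a bounded functional of a Poisson process with finite intensity $\mu$, and let $D_zG$ be its increment when the point $z$ is added. Then
$$\mathbb E[Ge^G]-\mathbb Ee^G\log\mathbb Ee^G\le\mathbb E\Big[e^G\int\psi(D_zG)\,d\mu(z)\Big],\qquad\psi(x):=xe^x-e^x+1.\tag{6.5}$$
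For $x\le0$, we have $\psi(x)\le\min(1,x^2)$.

Add one uniform edge at a uniform time in $[0,\rho N]$, and let $\delta\ge0$ be the resulting decrease of $T$. We claim that
$$\mathbb E\big[e^{\lambda T}\mathbf 1\{\delta\ge L\}\big]\le CL^{-7/6}\,\mathbb Ee^{\lambda T}\qquad(1\le L\le1/\lambda).\tag{6.6}$$
We may assume $L\le\rho N$, and set $M:=L^{7/8}$.

Condition on the first vertex $v$ of the added edge. Start $(S_s)$ from the set of all colorings of $[N]\setminus\{v\}$. Let $T'\ge T$ be the minimum of $\rho N$ and the first time at which $S_s$ is empty. With probability $e^{-p\rho}$, independently of $T'$, no original edge contains $v$ by time $\rho N$. Thus
$$\mathbb Ee^{\lambda T'}\le C\,\mathbb Ee^{\lambda T}.\tag{6.7}$$

The edges containing $v$ up to time $\rho N$, including the added one, give $D$ uniform stubs independent of $(S_s)$. Here $D-1$ is Poisson with mean $p\rho$. If $\delta\ge L$, then $T'\ge L$ and these stubs are fatal for $S_{T'-L}$.

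Let $T''\le T'$ be the minimum of $\rho N$ and the first time $s$ at which $\mathsf P_M(S_s)<\frac12$. On the event $\{0\le T'-L<T''\}$, Lemma 6.2 applies to $S_{T'-L}$. The contribution of this event to the left side of (6.6) is therefore at most
$$CM^{-4/3}\,\mathbb Ee^{\lambda T'}=CL^{-7/6}\,\mathbb Ee^{\lambda T'}.$$

It remains to treat $\{T'-T''\ge L\}$. Since $\mathsf P_M$ is monotone under inclusion, the strong Markov property gives $T'-T''>nM$ with probability at most $2^{-n}$, conditionally on the past at time $T''$. As $\lambda M\le\frac14$,
$$\mathbb E\big[e^{\lambda T'}\mathbf 1\{T'-T''\ge L\}\big]\le e^{-L/(4M)}\,\mathbb E\big[e^{\lambda T''}e^{(T'-T'')/(2M)}\big]\le Ce^{-L^{1/8}/4}\,\mathbb Ee^{\lambda T'}.$$
Together with (6.7), these two estimates prove (6.6).

Integrating (6.6) against $2\lambda^2L\,dL$ yields
$$\mathbb E\big[e^{\lambda T}\min(1,\lambda^2\delta^2)\big]\le C\lambda^{7/6}\,\mathbb Ee^{\lambda T}.$$
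For $g(\lambda):=\log\mathbb Ee^{\lambda T}$, inequality (6.5) then reads $\lambda g'-g\le CN\lambda^{7/6}$. Equivalently, $(g/\lambda)'\le CN\lambda^{-5/6}$. Since $g(\lambda)/\lambda\to\mathbb ET$ as $\lambda\to0$, integration completes the proof. ∎

*Proof of Theorem 1.1.* Take $d=\infty$ and $t=1$ in (4.2), and set
$$\rho_*:=\sup\{\rho:\mathsf e(\rho)=0\}.$$
The function $\mathsf e$ is nondecreasing and does not depend on $\Gamma$. The number $\rho_*$ is positive because, for small $\rho$, all but $o(N)$ edges lie in tree components. It is finite by a union bound, since each coloring violates an untwisted random edge with probability at least $q^{1-p}$.

Requiring distinct vertices in each edge, or using a Poisson number of edges, changes $\mathcal E_N$ by $o(N)$ in $L^1$. For $\rho>\rho_*$, we therefore have $\mathcal E_N>0$ with probability tending to one.

Now let $\rho<\rho_1<\rho_2<\rho_*$. There is a sequence $a_N=o(N)$ such that, with probability at least $\frac12$, the edges present at time $\rho_2N$ can all be satisfied after deleting at most $a_N$ of them. Retain each edge independently with probability $\rho_1/\rho_2$. The retained edges have the law of the process at time $\rho_1N$. With $T$ defined using the horizon $\rho_1N$, we obtain
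$$\mathbb P[T=\rho_1N]\ge\tfrac12(1-\rho_1/\rho_2)^{a_N}=e^{-o(N)}.$$
By Proposition 6.1, $\rho_1N-\mathbb ET\le CN\lambda^{1/6}+o(N)$ for every fixed small $\lambda$. Since $T\le\rho_1N$, it follows that $T/N\to\rho_1$ in probability. With probability tending to one, the edges present at time $(\rho+\rho_1)N/2$ are thus satisfiable and include the first $\lfloor\rho N\rfloor$ edges. ∎

## 7. The minimum bisection as a spin glass?

Zdeborová and Boettcher [27] predict that, on random regular graphs and at zero magnetization, Corollary 1.3 extends to every value of $\mathbb P[J_{ij}=-1]$. The value zero corresponds to the minimum bisection.

The argument above does not reach this range. For a random Ising coupling $J$, the analogue of (3.2) weights the term with $r$ replicas by $(-1)^{r+1}\mathbb E\tanh^r(\beta J)/r$. When ferromagnetic couplings are in the majority, the odd terms have the wrong sign for Lemma 3.1. Fixing the magnetization addresses only the term $r=1$.

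Convexity enters the proof only through Proposition 3.2, so the main missing input for the minimum bisection is an analogue of that proposition at zero magnetization. Corollary 1.3 shows that the remaining conjecture can be stated equivalently with the maximum cut or with the $\pm J$ ground state.
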